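\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{claim}[thm]{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Random coverings by arbitrary convex sets]{The capacity criterion for random coverings by arbitrary convex sets}
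\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a given compact set is covered by random translates of a sequence of convex sets. A second moment argument shows that a set of positive capacity, for a kernel built from the covering sets, is not covered. On the circle the converse is due to Shepp and Kahane. In higher dimensions it was known for homothetic simplices and, when the set to be covered is the whole torus, for balls. We prove the converse in every dimension, for every compact set, and for convex sets of arbitrary shapes and orientations. In the Poisson model, the probability of not being covered is comparable to the capacity, with a constant that depends only on the dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}
Let $g_1,g_2,\dots$ be open subsets of the torus $\T^d=\R^d/\mathbb Z^d$, and let $\omega_1,\omega_2,\dots$ be independent uniform points of $\T^d$. Dvoretzky's covering problem, first posed for arcs of the circle \cite{Dv}, asks which compact sets $A$ are almost surely contained in $\limsup_n(\omega_n+g_n)$.

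There is a natural candidate for the answer. Write $|\cdot|$ for volume, and put
\begin{equation}\label{e.kernel}
\xi_g(z):=|g\cap(g+z)|,\qquad K(z):=\exp\sum_n\xi_{g_n}(z).
\end{equation}
The capacity of $A$ is defined by
\[
\frac1{\Capa_K(A)}:=\inf_\sigma\iint K(x-y)\,\sigma(dx)\sigma(dy),
\]
where $\sigma$ runs over the probability measures on $A$. The normalised $\sigma$-mass of the points that avoid the first $n$ sets is a martingale, called a multiplicative chaos, whose second moment is governed by this double integral. It follows that sets of positive capacity are not covered, by an argument of Billard and Kahane \cite{Bi,K85}. The open part of the problem is the converse; see \cite[Chapter 11]{K85} and the survey \cite{K00}. The main known results are the following.

\begin{itemize}
\item For arcs of the circle, the converse was proved by Shepp \cite{Sh} when $A=\T$, and by Kahane \cite{K90} for every compact $A$. Anttila and Myllyoja \cite{AM} have extended it to arbitrary laws of the centres on the line.

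\item In dimension $d\ge2$, Kahane \cite{K90} obtained the capacity criterion when the $g_n$ are homothetic simplices.

\item For other shapes, \cite{EH,BE} give necessary conditions and sufficient conditions that do not match. The critical case of the scale invariant models of balls and boxes is settled in \cite{BJT}.

\item Zhou \cite{Zh} has recently proved that Euclidean balls cover the whole torus if and only if $\int K=\infty$. The proof uses an extinction bound for population recursions with positively associated inputs.
\end{itemize}

\subsection{Results}
In each of the exact criteria above, all the covering sets have the same shape. General convex sets provide neither the ordering that is available for arcs nor the single notion of scale that is available for balls. They may be long and thin in many different directions, and different parts of a fractal set $A$ may be sensitive to different directions. We show that the capacity criterion holds nevertheless. Apart from convexity, we only assume that the sets do not wrap around the torus.

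\begin{thm}\label{t.torus}
Let $d\ge1$ and $s<1$. Let $(g_n)$ be any sequence of non-empty open convex subsets of $(0,s)^d$, viewed as subsets of $\T^d$, and let $K$ be given by \eqref{e.kernel}. Then, for every compact $A\subset\T^d$,
\[
\P\Big(A\subset\limsup_{n}\,(\omega_n+g_n)\Big)=
\begin{cases}1&\text{if }\Capa_K(A)=0,\\ 0&\text{if }\Capa_K(A)>0.\end{cases}
\]
\end{thm}

We deduce this from a quantitative statement about the Poisson version of the model, which goes back to Mandelbrot \cite{Ma}. Let $\cK$ be the space of non-empty bounded open convex subsets of $\R^d$, with the Hausdorff distance, and let $m$ be a $\sigma$-finite Borel measure on $\cK$. Take a Poisson process of pairs $(u,g)$ with intensity $du\,m(dg)$. Let $F$ be the set of points that belong to none of the sets $u+g$, and put $K(z):=\exp\int\xi_g(z)\,m(dg)$.

\begin{thm}\label{t.poisson}
There is a constant $C_d$, depending only on $d$, such that for every $m$ and every compact $A\subset\R^d$,
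\[
\Capa_K(A)\le\P(F\cap A\neq\emptyset)\le C_d\Capa_K(A).
\]
\end{thm}

This is the analogue of Lyons' theorem for percolation on trees \cite{Ly}. The new statement is the upper bound. Our constant $C_d$ is very large.

\begin{remark}
For $A=\T^d$, Haar measure minimises the energy, because $K$ is an increasing limit of positive definite functions. The criterion then reads $\int K=\infty$, as in \cite{Sh,Zh}.
\end{remark}

\begin{remark}
The upper bound fails for general Poisson processes of sets. Let $A$ have $n\ge3$ points, and remove each of its subsets of size $n-1$ at rate one. Some point remains with probability at least $ne^{-n}$. The corresponding kernel is at least $e^{n-2}$, so the capacity is at most $e^{2-n}$.
\end{remark}

The plan of the proof comes from the work of Garban, Holden, Sep\'ulveda and Sun \cite{GHSS} on negative moments of Gaussian multiplicative chaos, where the base measure likewise has no scaling. They pass to the rooted measure of Kahane and Peyri\`ere \cite{KP}, and use the FKG inequality to decouple the neighbourhood of the root. This gives a weak estimate in terms of the energy, which they amplify by cutting the base measure into pieces.

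A probability of non-covering is itself a negative moment under a rooted measure. Indeed, cut $A$ into pieces, let $G_l$ be the event that $F$ meets the $l$-th piece, and let $N=\sum_l\1_{G_l}$. Then
\begin{equation}\label{e.negative}
\P(N>0)=\sum_l\P(G_l)\,\E\big[N^{-1}\,\big|\,G_l\big].
\end{equation}
The FKG inequality lets us replace the conditioning on $G_l$ by an explicit change of measure. In Section \ref{s.weak} we show that, when the energy is large, there are pieces for which this gains a fixed factor in \eqref{e.negative}. That section takes the place of the first estimate in \cite{GHSS}, and it needs a different argument. In Section \ref{s.main} we amplify the gain by induction.

\section{Preliminaries}

\subsection{The finite model}
Until Section \ref{ss.limit}, the set $A\subset\R^d$ is finite and $m=\sum_{j=1}^n\lambda_j\delta_{g_j}$ with $\lambda_j>0$. No constant will depend on $A$ or on $m$. Translating $g_j$ does not change the model, so we assume that its centroid is the origin. Put $v_j:=\lambda_j|g_j|$ and $\xi_j:=\lambda_j\xi_{g_j}$.

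A \textbf{trace} is a pair $\gamma=(j_\gamma,T_\gamma)$, where $T_\gamma$ is a non-empty subset of $A$, such that
\[
h_\gamma:=\lambda_{j_\gamma}\big|\{u:(u+g_{j_\gamma})\cap A=T_\gamma\}\big|>0 .
\]
The trace is \emph{present} if the Poisson process contains such a translate of $g_{j_\gamma}$, and \emph{absent} otherwise. There are finitely many traces. They are independent, and $\gamma$ is absent with probability $e^{-h_\gamma}$. A random variable is \emph{decreasing} if it cannot increase when a trace is switched from absent to present.

For a non-empty $B\subset A$ and a set $J$ of traces, put
\[
H_J(B):=\sum_{\gamma\in J:\ B\subset T_\gamma}h_\gamma .
\]
We drop the index when $J$ consists of all the traces. Thus $K(x-y)=e^{H(\{x,y\})}$. We also write $p(B):=\P(F\cap B\ne\emptyset)$.

\subsection{Rooted measures and energy}
We say that a non-empty $B\subset A$ is \textbf{alive} if no single present trace contains $B$. This event has probability $e^{-H(B)}$. It holds whenever $F$ meets $B$, and whenever some subset of $B$ is alive. The \textbf{measure rooted at $B$} is
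\[
\Q_B:=\P(\ \cdot\mid B\text{ is alive}).
\]
Under $\Q_B$ the traces that contain $B$ are absent, and the others keep their law. Hence
\begin{equation}\label{e.mono}
\Q_B[W]\ge\Q_S[W]\qquad\text{if $B\subset S$ and $W$ is decreasing.}
\end{equation}

We shall need base measures whose atoms are subsets of $A$.

\begin{definition}
A \textbf{weighted family} is a finite index set $I$, together with non-empty sets $B_i\subset A$ and weights $\mu_i>0$ for $i\in I$. For $X\subset I$ we write $\mu(X)=\sum_{i\in X}\mu_i$. The \textbf{chaos}, the \textbf{potential} and the \textbf{energy} of $X$ are
\begin{align*}
Z_X&:=\sum_{i\in X}\mu_i\,e^{H(B_i)}\1_{\{B_i\text{ is alive}\}},\\
U_X(i)&:=\Q_{B_i}[Z_X]=\sum_{i'\in X}\mu_{i'}e^{H(B_i\cup B_{i'})},\\
\cE(X)&:=\E[Z_X^2]=\sum_{i\in X}\mu_iU_X(i).
\end{align*}
A non-empty $X$ is \textbf{$t$-balanced} if $U_X\le t$ on $X$ and $\cE(X)\ge t\mu(X)/16$.
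\end{definition}

If $Y\subset Y'$ are subsets of a $t$-balanced set, then
\begin{equation}\label{e.remove}
\cE(Y)\le t\mu(Y)\qquad\text{and}\qquad\cE(Y')\le\cE(Y'\setminus Y)+2t\mu(Y).
\end{equation}

\begin{lemma}\label{l.balance}
If $\cE(X)\ge\tau\mu(X)>0$, then $X$ has a subset that is $t$-balanced for some $t\ge4\tau$.
\end{lemma}

\begin{proof}
Choose a non-empty $X_0\subset X$ that maximises $\cE(X_0)/\mu(X_0)$, and call the maximum $t/4$. Let $X_1=\{i\in X_0:U_{X_0}(i)\le t\}$. By Markov's inequality $\mu(X_0\setminus X_1)\le\mu(X_0)/4$, so $\cE(X_0\setminus X_1)\le\cE(X_0)/4$ by maximality. The triangle inequality in $L^2$ gives $\cE(X_1)\ge\cE(X_0)/4\ge t\mu(X_1)/16$.
\end{proof}

\subsection{Two correlation inequalities}
We use the FKG inequality for product measures.

\begin{thm}[Harris \cite{Ha}]\label{t.fkg}
Two increasing events of finitely many independent Bernoulli variables are positively correlated.
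\end{thm}

The second inequality says that removing dependence makes it easier for some point to stay uncovered. Comparisons of this kind are familiar for percolation on trees, see \cite{Ly,PP}.

\begin{lemma}\label{l.split}
Let $D_1,\dots,D_r$ be disjoint non-empty sets with $D_l\subset S_l\subset A$. Let $\zeta_1,\dots,\zeta_r$ be Bernoulli variables with means $q_l=\Q_{S_l}(F\cap D_l\neq\emptyset)$, independent of each other and of the traces. Then
\[
p(D_1\cup\dots\cup D_r)\le\P(\exists\, l:\ S_l\text{ is alive and }\zeta_l=1).
\]
\end{lemma}

\begin{proof}
Suppose that we partition one set $T_\gamma$, and let its parts be absent independently, each with probability $e^{-h_\gamma}$. This cannot decrease the probability that a given set is not covered. To see this, condition on all the other traces, and let $G$ be the part of the given set that they leave uncovered. If $G$ is empty or $G\not\subset T_\gamma$, nothing changes. Otherwise the conditional probability was $e^{-h_\gamma}$, and it is now at least $e^{-h_\gamma}$.

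Apply this to every trace in turn. As parts of $T_\gamma$ take the union of the $D_l$ with $S_l\subset T_\gamma$, each of the sets $T_\gamma\cap D_l$ with $S_l\not\subset T_\gamma$, and the rest. In the resulting model, $D_l$ is not covered exactly when two things happen. The first part of every $T_\gamma\supset S_l$ must be absent, and the present parts $T_\gamma\cap D_l$ with $S_l\not\subset T_\gamma$ must fail to cover $D_l$. The events of the second kind have probabilities $q_l$. They are independent of each other and of the first parts.
\end{proof}

\subsection{Regular sets}
Let $\|\cdot\|_j$ be the norm whose open unit ball is $g_j-g_j$. For a finite set $B$, let $\|B\|_j$ be its diameter in this norm. Put $D:=d(d+1)$ and $M:=2^{d+1}D$. We record three elementary facts.

First, for every finite $B\subset\R^d$ and every $x\in B$,
\begin{equation}\label{e.cut}
\lambda_j\big|\{u:x\in u+g_j,\ B\not\subset u+g_j\}\big|\le Dv_j\|B\|_j .
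\end{equation}
Indeed, a convex body $g$ with centroid $0$ satisfies Minkowski's inclusion $-g\subset dg$, so that $g-g\subset(d+1)g$. If $\eps:=(d+1)\|B\|_j<1$, then $B\subset u+g_j$ whenever $x-u\in(1-\eps)g_j$, and $1-(1-\eps)^d\le d\eps$. If $\eps\ge1$ the bound is trivial.

Second, for all $z\in\R^d$,
\begin{equation}\label{e.gain}
\xi_j(z/M)-\xi_j(z)\ge2^{-d-1}v_j\|z\|_j\,\1_{\{\|z\|_j\le2^d\}}.
\end{equation}
Indeed, $\xi_{g_j}(z)$ is the integral of $(\text{length}-|z|)_+$ over the chords of $g_j$ parallel to $z$, and these chords have length at most $|z|/\|z\|_j$. So the left side is non-negative, and $\xi_j(z)\le v_j(1-\|z\|_j)_+$. On the other hand, \eqref{e.cut} gives $\xi_j(z/M)\ge v_j(1-2^{-d-1}\|z\|_j)$.

Third, every compact $C\subset\R^d$ contains vectors $z_1,\dots,z_r$, with $r\le d$, such that
\begin{equation}\label{e.basis}
C\subset[-1,1]z_1+\dots+[-1,1]z_r .
\end{equation}
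It suffices to choose in $C$ a basis of its linear span with maximal volume, and to apply Cramer's rule.

\begin{definition}
A non-empty set $B\subset A$ is \textbf{$a$-regular} if
\[
\alpha(B):=\sum_{j:\ \|B\|_j\le2^d}v_j\|B\|_j\le a .
\]
A weighted family is $a$-regular if all its sets are.
\end{definition}

Roughly speaking, $\alpha(B)$ counts the covering sets that are larger than $B$ and whose boundary passes near $B$. Single points are $0$-regular.

\begin{lemma}\label{l.star}
Let $S$ be a union of $a$-regular sets that have a point in common. Then $S$ is $2da$-regular.
\end{lemma}

\begin{proof}
Let $x$ be the common point, and apply \eqref{e.basis} to $S-x$. Each point $x+z_k$ lies in one of the given sets, say $B_k$. Then $\|S\|_j\le2\sum_k\|B_k\|_j$, and $\|S\|_j\le2^d$ implies $\|B_k\|_j\le2^d$. Hence $\alpha(S)\le2\sum_k\alpha(B_k)$.
\end{proof}

The next lemma shows that pairs with an irregular union carry little energy.

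\begin{lemma}\label{l.regular}
For all $a\ge0$ and $\eps>0$ there is $a'=a'(d,a,\eps)>a$ such that, for any two $a$-regular weighted families $I$ and $I'$,
\[
\sum_{i\in I,\ i'\in I'}\mu_i\mu_{i'}\,e^{H(B_i\cup B_{i'})}\,\1_{\{\alpha(B_i\cup B_{i'})>a'\}}\le\eps\sqrt{\cE(I)\cE(I')}.
\]
\end{lemma}

\begin{proof}
For each index $i$ pick $x_i\in B_i$, and put $\chi_j(i)=\1_{\{\|B_i\|_j\le2^d\}}$. For $r\ge1$ define
\[
k_r(i,i'):=\exp\sum_j\chi_j(i)\chi_j(i')\,\xi_j\Big(\frac{x_i-x_{i'}}r\Big),
\]
and $k_r(I,I'):=\sum_{i\in I,i'\in I'}\mu_i\mu_{i'}k_r(i,i')$. A translate of $g_j$ that contains $B_i\cup B_{i'}$ contains $x_i$ and $x_{i'}$, and its existence forces $\chi_j(i)=\chi_j(i')=1$. Together with \eqref{e.cut}, this gives
\begin{equation}\label{e.k1}
e^{H(B_i\cup B_{i'})}\le k_1(i,i')\le e^{2Da}e^{H(B_i\cup B_{i'})}.
\end{equation}
The diameter $\|B_i\cup B_{i'}\|_j$ lies between the maximum and the sum of $\|B_i\|_j$, $\|B_{i'}\|_j$ and $\|x_i-x_{i'}\|_j$. So \eqref{e.gain} yields
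\[
\alpha(B_i\cup B_{i'})\le2a+2^{d+1}\log\frac{k_M(i,i')}{k_1(i,i')}.
\]
The sum in the lemma is therefore at most $\exp(-2^{-d-1}(a'-2a))\,k_M(I,I')$.

To bound $k_M(I,I')$, expand the exponential in its power series and use the identity $\xi_V\xi_{V'}=\int\xi_{V\cap(u+V')}\,du$. This writes $k_r(I,I')-\mu(I)\mu(I')$ as a mixture, with non-negative weights that do not depend on $r$, of terms
\[
r^{-d}\int_{\R^d}\mu^\chi_I(u+rV)\,\mu^\chi_{I'}(u+rV)\,du .
\]
Here $V\in\cK$, the function $\chi$ is a product of some of the $\chi_j$, and $\mu^\chi_I=\sum_{i\in I}\mu_i\chi(i)\delta_{x_i}$. By Cauchy--Schwarz, $k_M(I,I')^2\le k_M(I,I)k_M(I',I')$. By John's theorem, $MV$ can be covered by $N_d$ translates of $V$, with $N_d$ depending only on $d$. Hence
\[
k_M(I,I)\le N_d^2\,k_1(I,I)\le N_d^2e^{2Da}\cE(I)
\]
by \eqref{e.k1}, and the same holds for $I'$. It remains to take $a'$ large.
\end{proof}

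\section{The chaos is large with positive rooted probability}\label{s.weak}

Let $I$ be a $t$-balanced family. Under the measure rooted at a typical atom, $Z_I$ has mean of order $t$. In this section we show that $Z_I$ is of order $t$ with a probability bounded below. Moreover, this remains true when the root is enlarged to a block of atoms whose own energy per unit mass is of order $t$.

\begin{prop}\label{p.blocks}
For every $a\ge0$ there are $c\in(0,1)$ and $a^*>0$, depending only on $d$ and $a$, with the following property. Let $I$ be an $a$-regular and $t$-balanced weighted family. Then there are disjoint non-empty sets $X_1,\dots,X_r\subset I$ and $a^*$-regular sets $S_1,\dots,S_r\subset A$, with $B_i\subset S_l$ for all $i\in X_l$, such that
\begin{enumerate}[(a)]
\item $\sum_l\mu(X_l)\ge c\mu(I)$;
\item $\cE(X_l)\ge ct\mu(X_l)$ for every $l$;
\item $\Q_{S_l}(Z_I>ct)\ge c$ for every $l$.
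\end{enumerate}
\end{prop}

The proposition rests on a weighted decomposition of the energy. For a weighted family $I$ and $S\subset A$, write $I_S:=\{i\in I:B_i\subset S\}$.

\begin{lemma}\label{l.key}
For every $a>0$ there are numbers $\kappa_a(S)\ge0$, indexed by the non-empty subsets $S$ of $A$, with the following properties.
\begin{enumerate}[(i)]
\item For every non-empty $B\subset A$, we have $\sum_{S\supset B}\kappa_a(S)\le e^{H(B)}$.
\item If $B$ is $a$-regular, then $\sum_{S\supset B}\kappa_a(S)\ge2^{-d}e^{-4dDa}\,e^{H(B)}$.
\item For every weighted family $I$ and every decreasing function $W>0$ of the traces,
\[
\sum_S\kappa_a(S)\,\frac{\mu(I_S)^2}{\sqrt{\Q_S[W]}}\le3^d\,\E\Big[\frac{Z_I^2}{\sqrt W}\Big].
\]
\end{enumerate}
\end{lemma}

We prove (iii) by a Bellman function argument, removing the traces one at a time. A constant is lost each time a trace is selected. The order is therefore chosen adaptively, by the column pivoting rule of numerical linear algebra \cite{BG}, so that $d$ selections are enough. The consequence \eqref{e.poor} below plays the same role as the surrogate maximum principle on products of two or three trees in \cite{AMPS,MPVZ}.

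\begin{proof}[Proof of Lemma \ref{l.key}]
Let $\varphi(y,w)=y^2/\sqrt w$. Given real numbers $y_0,y_1$ and $0<w_0\le w_1$, let $(y_s,w_s)_{s\in[0,1]}$ be the linear interpolation. Put $\Delta=y_1-y_0$ and $b=y_s(w_1-w_0)/w_s$. Then
\[
\frac{d^2}{ds^2}\varphi(y_s,w_s)=\frac{2\Delta^2-2\Delta b+\frac34b^2}{\sqrt{w_s}}\ge\frac23\varphi(\Delta,w_1).
\]
It follows that
\begin{equation}\label{e.two}
(1-s)\varphi(y_0,w_0)+s\varphi(y_1,w_1)\ge\varphi(y_s,w_s)+\frac{s(1-s)}3\varphi(\Delta,w_1).
\end{equation}

\emph{Removing one trace.} Put $\eta_\gamma=e^{h_\gamma}\1_{\{\gamma\text{ is absent}\}}$. A \emph{state} is a pair $(P,J)$ of disjoint sets of traces. We call the traces of $P$ selected and those of $J$ active. Let $V_P=A\cap\bigcap_{\gamma\in P}T_\gamma$, and define
\begin{align*}
Z_{S,J}&:=\sum_{i\in I_S}\mu_i\prod_{\gamma\in J:\ B_i\subset T_\gamma}\eta_\gamma,\\
W_{P,J}&:=\E\big[W\,\big|\,(\eta_\gamma)_{\gamma\in J},\text{ all traces of $P$ are absent}\big],\\
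\Phi(P,J)&:=\E\big[\varphi(Z_{V_P,J},W_{P,J})\big].
\end{align*}
Take $\gamma\in J$, and write $J'=J\setminus\{\gamma\}$ and $P'=P\cup\{\gamma\}$. Condition on the traces of $J'$ and apply \eqref{e.two} with $s=e^{-h_\gamma}$, where the index $1$ stands for the absence of $\gamma$. We have $w_0\le w_1=W_{P',J'}$ because $W$ is decreasing. Also $(y_s,w_s)=(Z_{V_P,J'},W_{P,J'})$ and $\Delta=e^{h_\gamma}Z_{V_{P'},J'}$. Therefore
\begin{equation}\label{e.rec}
\Phi(P,J)\ge\Phi(P,J')+\tfrac13(e^{h_\gamma}-1)\,\Phi(P',J').
\end{equation}
For a non-empty $B\subset A$, the quantity $\Psi(P,J):=\1_{\{B\subset V_P\}}e^{H_J(B)}$ satisfies
\begin{equation}\label{e.rec2}
\Psi(P,J)=\Psi(P,J')+(e^{h_\gamma}-1)\,\Psi(P',J').
\end{equation}

\emph{The order of removal.} We build a finite binary tree of states. At the root, $P$ is empty and all traces are active. A state is a leaf if $J=\emptyset$ or if $P$ has $d$ elements. A state with $k$ selected traces carries linearly independent vectors $\ell_1,\dots,\ell_k\in\R^d$, whose span we denote by $L_k$. Let
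\[
g_j^*:=\{\ell\in\R^d:|\ell\cdot z|\le\|z\|_j\text{ for all }z\}.
\]
At a state that is not a leaf, choose $\gamma\in J$ and $\ell\in g^*_{j_\gamma}$ so that $\dist(\ell,L_k)$ is maximal. The maximum is positive, since $g_j^*$ is compact with non-empty interior. The two children are $(P,J')$, with the same vectors, and $(P',J')$, with the additional vector $\ell_{k+1}=\ell$. The tree does not depend on $I$, $W$ or $B$. We postpone the proof of the following property.

\begin{claim}\label{c.pivot}
If $(P,J)$ is a leaf, $\gamma\in J$ and $x,y\in V_P$, then $\|x-y\|_{j_\gamma}\le2^d$.
\end{claim}

Put $\beta_P=\prod_{\gamma\in P}(e^{h_\gamma}-1)$. Iterating \eqref{e.rec} and \eqref{e.rec2} down the tree gives
\begin{align}
\E\big[Z_I^2/\sqrt W\big]&\ge3^{-d}\sum_{\text{leaves}}\beta_P\,\Phi(P,J),\label{e.leaves}\\
e^{H(B)}&=\sum_{\text{leaves}}\beta_P\,\1_{\{B\subset V_P\}}e^{H_J(B)}.\label{e.leaves2}
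\end{align}

\emph{Definition of $\kappa_a$.} To each leaf we attach a measure $\rho=\rho_{P,J}$ on the non-empty subsets of $V_P$. Leaves with $V_P=\emptyset$ are ignored. If $J=\emptyset$, then $\rho$ is the unit mass at $V_P$. Otherwise let $J^*=\{j_\gamma:\gamma\in J\}$, and consider the norm and the ball
\[
\psi(z):=\sum_{j\in J^*}v_j\|z\|_j,\qquad E:=\{\psi\le2a\}.
\]
In this case $\rho$ is the image of $du/|E|$ under $u\mapsto V_P\cap(u+E)$, restricted to non-empty sets. Define
\[
\kappa_a(S):=\sum_{\text{leaves}}\beta_P\,\rho_{P,J}(S)\,e^{H_J(S)}.
\]
Every non-empty $B$ satisfies $\rho(\{S:S\supset B\})\le\1_{\{B\subset V_P\}}$, and $H_J(S)\le H_J(B)$ for $S\supset B$. So (i) follows from \eqref{e.leaves2}.

For (ii), let $B$ be $a$-regular, let $x\in B$, and consider a leaf with $B\subset V_P$ and $J\neq\emptyset$. By Claim \ref{c.pivot}, every $j\in J^*$ appears in the sum that defines $\alpha(B)$. Hence $B$ has $\psi$-diameter at most $a$. Thus $B\subset u+E$ whenever $\psi(u-x)\le a$, and
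\[
\rho(\{S:S\supset B\})\ge2^{-d}.
\]
Now let $S\supset B$ have positive $\rho$-mass. Then $S-S\subset\{\psi\le4a\}$. Applying \eqref{e.basis} to $S-S$, we obtain $\sum_{j\in J^*}v_j\|S\|_j\le\sum_k\psi(z_k)\le4da$. By \eqref{e.cut},
\[
H_J(S)\ge H_J(B)-4dDa.
\]
Both bounds are trivial when $J=\emptyset$. So (ii) follows from \eqref{e.leaves2} as well.

For (iii), fix a leaf. The union $B_i\cup B_{i'}$ is contained in sets $S$ of total $\rho$-mass at most one. Expanding the squares therefore gives
\[
Z_{V_P,J}^2\ge\sum_S\rho(S)Z_{S,J}^2 .
\]
Fix a non-empty $S\subset V_P$. The variable $Z_{S,J}$ has mean $\mu(I_S)$. It vanishes outside the event $G$ that all active traces containing $S$ are absent, and $\P(G)=e^{-H_J(S)}$. All selected traces contain $S$, and $W$ is decreasing, so $\E[W_{P,J}\mid G]\le\Q_S[W]$. The function $\varphi$ is convex, and Jensen's inequality on $G$ gives
\[
\E\big[\varphi(Z_{S,J},W_{P,J})\big]\ge e^{H_J(S)}\frac{\mu(I_S)^2}{\sqrt{\Q_S[W]}}.
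\]
Inserting the last two displays in \eqref{e.leaves} proves (iii).
\end{proof}

\begin{proof}[Proof of Claim \ref{c.pivot}]
Since $J\ne\emptyset$, the leaf has $d$ selected traces. Let $e_1,\dots,e_d$ be the Gram--Schmidt basis obtained from $\ell_1,\dots,\ell_d$, and put $r_k=\ell_k\cdot e_k=\dist(\ell_k,L_{k-1})$. Let $\ell$ be either a vector of $g^*_{j_\gamma}$ or one of $\ell_{k+1},\dots,\ell_d$. Then $\ell$ was a candidate when $\ell_k$ was chosen, so
\[
|\ell\cdot e_k|\le\dist(\ell,L_{k-1})\le r_k .
\]
Put $z=x-y$ and $b_k=r_k|e_k\cdot z|$. Both $x$ and $y$ lie in the $k$-th selected trace, so $|\ell_k\cdot z|\le1$. Expanding $\ell_k$ in the basis gives $b_k\le1+b_1+\dots+b_{k-1}$, and hence $b_k\le2^{k-1}$. For every $\ell\in g^*_{j_\gamma}$ we obtain $|\ell\cdot z|\le\sum_kb_k<2^d$. The claim follows by duality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.blocks}]
The statement is unchanged if the weights and $t$ are multiplied by the same number, so we assume $\mu(I)=1$. All constants below depend only on $d$ and $a$. We write $Z=Z_I$, and we call a pair or a triple of indices $b$-regular if the union of its sets is $b$-regular.

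For $b>0$, let $\Lambda_b$ be the measure that gives mass $\kappa_b(S)\mu(I_S)^2$ to $S$. By Lemma \ref{l.key}(i), its total mass is at most $\cE(I)\le t$. For $\delta\in(0,1)$, say that $S$ is \emph{$\delta$-rich} if $\Q_S(Z>\delta t)\ge\delta^2$. By \eqref{e.mono}, non-empty subsets of a $\delta$-rich set are $\delta$-rich. The variable $W=\delta^2+\1_{\{Z>\delta t\}}$ is decreasing, and
\[
\E\big[Z^2/\sqrt W\big]\le\E[Z^2]+t\,\E[Z]\le2t .
\]
If $S$ is not $\delta$-rich, then $\Q_S[W]\le2\delta^2$. So Lemma \ref{l.key}(iii) gives
\begin{equation}\label{e.poor}
\Lambda_b(\{S:S\text{ is not $\delta$-rich}\})\le3^{d+1}\delta t\qquad\text{for all }b>0.
\end{equation}

\emph{Step 1: many pairs are rich.} By Lemma \ref{l.regular} there is $a_1>a$ such that the $a_1$-regular pairs contribute at least $t/32$ to $\cE(I)$. By Lemma \ref{l.key}(ii), there is $c_1>0$ with
\[
\sum_S\kappa_{a_1}(S)\sum_{\substack{(i,i')\in I_S^2\\ a_1\text{-regular}}}\mu_i\mu_{i'}\ge2c_1t .
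\]
Take $\delta_1=3^{-d-1}c_1$. By \eqref{e.poor}, the $\delta_1$-rich sets contribute at least $c_1t$ to this sum. Let $\Gamma$ be the set of pairs $(i,i')$ such that $B_i\cup B_{i'}$ is $a_1$-regular and $\delta_1$-rich. We view $\Gamma$ as a weighted family, with sets $B_i\cup B_{i'}$ and weights $\nu_{ii'}=\mu_i\mu_{i'}e^{H(B_i\cup B_{i'})}$. By Lemma \ref{l.key}(i), its total weight is at least $c_1t$. Therefore
\begin{equation}\label{e.triples}
\sum_{(i,i')\in\Gamma}\ \sum_{i''\in I}\nu_{ii'}\mu_{i''}e^{H(B_i\cup B_{i'}\cup B_{i''})}
=\sum_{(i,i')\in\Gamma}\nu_{ii'}\,\Q_{B_i\cup B_{i'}}[Z]\ge c_1\delta_1^3t^2 .
\end{equation}

\emph{Step 2: many sets have a large energy of their own.} The function $H$ decreases when its argument grows, and $\sum_{i'}\nu_{ii'}\le t\mu_i$. Hence $\cE(\Gamma)\le t^2\cE(I)\le t^3$. Apply Lemma \ref{l.regular} to $\Gamma$ and $I$ with $\eps=c_1\delta_1^3/2$. It gives $a_2$ such that the $a_2$-regular triples contribute at least $c_1\delta_1^3t^2/2$ to \eqref{e.triples}. From now on write $\kappa=\kappa_{a_2}$ and $\Lambda=\Lambda_{a_2}$. The pairs of $\Gamma$ that lie in $I_S^2$ have total weight at most $\cE(I_S)$. So, by Lemma \ref{l.key}(ii), there is $c_2>0$ with
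\[
\sum_S\kappa(S)\,\mu(I_S)\,\cE(I_S)\ge16c_2t^2 .
\]
Say that $S$ is \emph{full} if $\cE(I_S)\ge8c_2t\mu(I_S)>0$. The other sets contribute at most $8c_2t^2$ to this sum. Since $\cE(I_S)\le t\mu(I_S)$, the full sets have $\Lambda$-mass at least $8c_2t$.

\emph{Step 3: regularity.} Take $\delta_2=3^{-d-1}c_2$, and let $a_3$ be given by Lemma \ref{l.regular} with $\eps=c_2^2$. Let $\cS$ be the collection of full, $\delta_2$-rich sets $S$ such that
\begin{equation}\label{e.few}
\sum_{\substack{(i,i')\in I_S^2\\ \text{not }a_3\text{-regular}}}\mu_i\mu_{i'}\le c_2\,\mu(I_S)^2 .
\end{equation}
By Lemma \ref{l.key}(i) and the choice of $a_3$, the sets that violate \eqref{e.few} have $\Lambda$-mass at most $c_2t$. Together with \eqref{e.poor}, this gives $\Lambda(\cS)\ge6c_2t$.

Let $S\in\cS$. By \eqref{e.few} there is $i_0\in I_S$ such that the set $X_S$ of those $i\in I_S$ for which $(i_0,i)$ is $a_3$-regular satisfies $\mu(I_S\setminus X_S)\le c_2\mu(I_S)$. Put $\widehat S=B_{i_0}\cup\bigcup_{i\in X_S}B_i$. This set is $2da_3$-regular by Lemma \ref{l.star}. It is $\delta_2$-rich because it is contained in $S$.

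\emph{Step 4: disjointness.} We choose the blocks one after another. Let $O$ be the union of the sets $X_l$ chosen so far. If some $S\in\cS$ satisfies $\mu(I_S\cap O)\le c_2\mu(I_S)$, we take $X_S\setminus O$ as the next $X_l$, and put $S_l=\widehat S$. By \eqref{e.remove},
\[
\cE(X_l)\ge\cE(I_S)-4c_2t\mu(I_S)\ge4c_2t\mu(I_S).
\]
This gives (b). It also shows that $X_l$ is non-empty, so the procedure stops. At that point $\mu(I_S\cap O)>c_2\mu(I_S)$ for all $S\in\cS$. By Lemma \ref{l.key}(i),
\[
6c_2^2t\le c_2\Lambda(\cS)\le\sum_S\kappa(S)\mu(I_S)\mu(I_S\cap O)\le\sum_{i\in O}\mu_iU_I(i)\le t\mu(O).
\]
This gives (a), and (c) holds because $S_l$ is $\delta_2$-rich. We may take $a^*=2da_3$ and $c=\min\{6c_2^2,4c_2,\delta_2^2\}$.
\end{proof}

\section{Proof of the main results}\label{s.main}

We first iterate Proposition \ref{p.blocks} to show that, when the energy is large, the union bound overestimates some survival probability by a large factor. We then apply this to a set for which the ratio in Theorem \ref{t.poisson} is maximal.

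\subsection{The bootstrap}
Let $(B_i)_{i\in I}$ be finitely many non-empty subsets of $A$. Let $\zeta_i$ be Bernoulli variables with means $q_i>0$, independent of each other and of the traces. We say that $i$ \emph{survives} if $B_i$ is alive and $\zeta_i=1$. We give $i$ the weight $\mu_i=q_ie^{-H(B_i)}$, which is its probability of survival. Then $Z_X=\sum_{i\in X}q_i\1_{\{B_i\text{ is alive}\}}$. Let $G(X)$ be the event that some $i\in X$ survives. Given the traces, its probability is at least $1-e^{-Z_X}$.

\begin{prop}\label{p.boot}
For every $a\ge0$ there are $\theta\in(0,1)$ and positive numbers $t_0,t_1,\dots$, depending only on $d$ and $a$, with the following property. Suppose that all the $B_i$ are $a$-regular. Then every non-empty $X\subset I$ with $\cE(X)\ge t_k\mu(X)$ has a non-empty subset $Y$ such that
\begin{equation}\label{e.thin}
\P(G(Y))\le\theta^k\mu(Y).
\end{equation}
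\end{prop}

\begin{proof}
Let $c$ be given by Proposition \ref{p.blocks}, and put $\theta=1-c^3/32$. Call $Y$ \emph{$k$-thin} if it satisfies \eqref{e.thin}. The empty set is $k$-thin, and so is any disjoint union of $k$-thin sets. Every set is $0$-thin, so we may take $t_0=1$.

Assume that $t_k$ has been found. Choose $t_{k+1}$ so large that, for all $t\ge t_{k+1}$,
\begin{equation}\label{e.large}
\frac{ct}2\ge\max\{1,t_k\}\qquad\text{and}\qquad\frac2{ct}\Big(\theta^{-k-1}+\sqrt{t\,t_k}\Big)\le\frac{c^3}8 .
\end{equation}
Suppose, for a contradiction, that $\cE(X)\ge t_{k+1}\mu(X)>0$ and that $X$ has no non-empty $(k+1)$-thin subset. By Lemma \ref{l.balance} we may assume that $X$ is $t$-balanced for some $t\ge t_{k+1}$. Let $(X_l,S_l)_{1\le l\le r}$ be given by Proposition \ref{p.blocks} applied to $X$.

For $l\ge1$, let $Y_l$ be a maximal $k$-thin subset of $X_l$. Then $X_l\setminus Y_l$ has no non-empty $k$-thin subset, so $\cE(X_l\setminus Y_l)\le t_k\mu(X_l)$ by the induction hypothesis. Property (b), together with \eqref{e.remove} and \eqref{e.large}, gives $\mu(Y_l)\ge c\mu(X_l)/4$. By (a),
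\begin{equation}\label{e.mass}
\sum_{l\ge1}\mu(Y_l)\ge\frac{c^2}4\mu(X).
\end{equation}
Let $Y_0$ be a maximal $k$-thin subset of $X\setminus\bigcup_{l\ge1}Y_l$. Put $Y=\bigcup_{l\ge0}Y_l$ and $R=X\setminus Y$. As before, $\cE(R)\le t_k\mu(X)$. We shall show that $Y$ is $(k+1)$-thin.

For $l\ge1$ put $b_l:=\Q_{S_l}(G(Y\setminus Y_l))$. To bound $b_l$ from below using (c), we check that $Y_l$ and $R$ contribute little to $Z_X$. The event $G(Y_l)$ implies that $S_l$ is alive, and $Y_l$ is not $(k+1)$-thin. Hence $e^{-H(S_l)}>\theta^{k+1}\mu(Y_l)$, that is,
\[
\Q_{S_l}[Z_{Y_l}]=\mu(Y_l)e^{H(S_l)}<\theta^{-k-1}.
\]
By \eqref{e.mono} and Cauchy--Schwarz,
\[
\sum_{l\ge1}\mu(Y_l)\,\Q_{S_l}[Z_R]\le\sum_{i\in X}\mu_i\Q_{B_i}[Z_R]=\E[Z_XZ_R]\le\sqrt{t\,t_k}\;\mu(X).
\]
If $Z_X>ct$ and $Z_{Y_l}+Z_R\le ct/2$, then $Z_{Y\setminus Y_l}\ge1$. In that case $G(Y\setminus Y_l)$ has conditional probability at least $1/2$ given the traces. So (c) and Markov's inequality give
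\[
b_l\ge\frac12\Big(c-\frac2{ct}\,\Q_{S_l}[Z_{Y_l}+Z_R]\Big).
\]
Summing over $l$, and using \eqref{e.large} and \eqref{e.mass}, we obtain
\begin{equation}\label{e.bl}
\sum_{l\ge1}\mu(Y_l)\,b_l\ge\frac12\Big(\frac{c^3}4-\frac{c^3}8\Big)\mu(X)\ge\frac{c^3}{16}\mu(Y).
\end{equation}

Now let $N$ be the number of $l\ge0$ for which $G(Y_l)$ occurs. Fix $l\ge1$. The measure $\Q_{S_l}$ is a product measure. The events $G(Y_l)$ and $G(Y\setminus Y_l)$ are increasing in the variables $\zeta_i$ and $\1_{\{\gamma\text{ is absent}\}}$. Since $G(Y_l)$ implies that $S_l$ is alive, Theorem \ref{t.fkg} gives
\[
\P(N\ge2\mid G(Y_l))=\Q_{S_l}\big(G(Y\setminus Y_l)\,\big|\,G(Y_l)\big)\ge b_l .
\]
Hence $\E[N^{-1}\mid G(Y_l)]\le1-b_l/2$. Put $b_0=0$. Each $Y_l$ is $k$-thin, so \eqref{e.negative} and \eqref{e.bl} yield
\[
\P(G(Y))\le\sum_{l\ge0}\theta^k\mu(Y_l)\Big(1-\frac{b_l}2\Big)\le\theta^k\Big(1-\frac{c^3}{32}\Big)\mu(Y)=\theta^{k+1}\mu(Y).
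\]
The set $Y$ is non-empty by \eqref{e.mass}, which is the desired contradiction.
\end{proof}

\subsection{Finite sets}

\begin{prop}\label{p.finite}
In the finite model, $p(A)\le C_d\Capa_K(A)$, where $C_d$ depends only on $d$.
\end{prop}

\begin{proof}
Let $c$ and $a^*$ be the constants of Proposition \ref{p.blocks} for $a=0$. Let $\theta$ and $(t_k)$ be the constants of Proposition \ref{p.boot} for $a=a^*$. Fix $k$ with $2c^{-3}\theta^k<1$. All these numbers depend only on $d$.

Let $L$ be the maximum of $p(B)/\Capa_K(B)$ over the non-empty sets $B\subset A$, attained at $A_0$. We have to bound $L$. Order $A_0$ arbitrarily, and let $\sigma(x)$ be the probability that $x$ is the first point of $F\cap A_0$. Then
\begin{equation}\label{e.core}
\sigma(B)\le p(B)\quad\text{for all }B\subset A_0,\qquad\sigma(A_0)=p(A_0).
\end{equation}
The points of positive $\sigma$-mass form a $0$-regular weighted family. Its energy is at least $\sigma(A_0)^2/\Capa_K(A_0)=L\sigma(A_0)$. By Lemma \ref{l.balance} it has a $t$-balanced subset $X$ with $t\ge4L$. Let $(X_l,S_l)_{1\le l\le r}$ be given by Proposition \ref{p.blocks} applied to $X$, and put
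\[
D_l:=\{x\in X_l:U_{X_l}(x)\ge ct/2\}.
\]
Since $U_{X_l}\le t$, property (b) gives $\sigma(D_l)\ge c\sigma(X_l)/2$.

Every probability measure on $D_l$ has mutual energy at least $ct/2$ with the restriction of $\sigma$ to $X_l$. By Cauchy--Schwarz,
\[
\Capa_K(D_l)\le\frac{\cE(X_l)}{(ct/2)^2}\le\frac{4\sigma(X_l)}{c^2t}.
\]
We now use the maximality of $L$, together with $4L\le t$, to get
\begin{equation}\label{e.tight}
\sigma(D_l)\le p(D_l)\le L\Capa_K(D_l)\le2c^{-3}\sigma(D_l).
\end{equation}

Consider the setting of Proposition \ref{p.boot} with $I=\{1,\dots,r\}$, the sets $S_l$, and $q_l=\Q_{S_l}(F\cap D_l\ne\emptyset)$. The weights are $\mu_l=p(D_l)$. By \eqref{e.tight} and (a), $\mu(I)\ge c^2\sigma(X)/2$. By (c),
\[
\E[Z_IZ_X]=\sum_l\mu_l\,\Q_{S_l}[Z_X]\ge c^2t\mu(I).
\]
Since $\E[Z_X^2]\le t\sigma(X)$, Cauchy--Schwarz gives $\cE(I)\ge c^6t\mu(I)/2$.

Suppose that $c^6t/2\ge t_k$. Then some non-empty $Y\subset I$ satisfies \eqref{e.thin}. Put $B=\bigcup_{l\in Y}D_l$. Using in turn \eqref{e.core}, Lemma \ref{l.split}, \eqref{e.thin} and \eqref{e.tight}, we find
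\[
\sigma(B)\le p(B)\le\P(G(Y))\le\theta^k\mu(Y)\le2c^{-3}\theta^k\sigma(B).
\]
This is impossible, because $\sigma(B)>0$. Hence $4L\le t<2c^{-6}t_k$.
\end{proof}

\subsection{Compact sets and the torus}\label{ss.limit}

\begin{proof}[Proof of Theorem \ref{t.poisson}]
Choose Borel sets $\cK_n\uparrow\cK$ of finite $m$-measure, such that all the elements of $\cK_n$ lie in the ball $B(0,n)$. Let $F_n$ be the set left uncovered by the pairs $(u,g)$ with $g\in\cK_n$. For a probability measure $\sigma$ on $A$, the variable $\sigma(F_n)/\P(0\in F_n)$ has mean one and second moment at most $\iint K(x-y)\sigma(dx)\sigma(dy)$. So $\P(F_n\cap A\ne\emptyset)\ge\Capa_K(A)$. The compact sets $F_n\cap A$ decrease to $F\cap A$, and the lower bound follows.

For the upper bound, note first that Proposition \ref{p.finite} holds for a finite set $A$ and any finite measure $m$ carried by uniformly bounded sets. Indeed, both sides are continuous functions of the finitely many numbers $\int|\{u:(u+g)\cap A=T\}|\,m(dg)$, where $\emptyset\ne T\subset A$. By the law of large numbers, these can be approximated using finitely supported measures.

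Now let $A$ be compact, and let $A_n\subset A$ be a finite $1/n$-net. Replace each $g\in\cK_n$ by the convex set $g^{(n)}=\{x:\dist(x,g^c)>1/n\}$. Discard the sets that become empty, and those outside $\cK_n$. Let $K_n$ be the kernel of this model. If $x\in F\cap A$, then a point of $A_n$ within distance $1/n$ of $x$ is uncovered in the new model. Hence
\[
\P(F\cap A\neq\emptyset)\le C_d\Capa_{K_n}(A_n)\le C_d\Capa_{K_n}(A).
\]
The kernels $K_n$ are continuous and increase to $K$. Let $\sigma_n$ be a probability measure on $A$ of minimal $K_n$-energy, and let $\sigma$ be a weak limit point of $(\sigma_n)$. For each fixed $k$, the $K_k$-energy of $\sigma$ is at most $\lim_n1/\Capa_{K_n}(A)$. By monotone convergence, so is its $K$-energy. Thus $\lim_n\Capa_{K_n}(A)\le\Capa_K(A)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.torus}]
Write $v_n=|g_n|$, and let $\pi_k(A)$ be the probability that $A\not\subset\bigcup_{n\ge k}(\omega_n+g_n)$. This is non-decreasing in $k$. By Kolmogorov's zero-one law, it suffices to show that, for all large $k$, we have $\pi_k(A)=0$ if and only if $\Capa_K(A)=0$.

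\emph{Case 1: $\sum v_n^2=\infty$.} For every probability measure $\sigma$ on $\T^d$,
\[
\iint\xi_{g_n}(x-y)\,\sigma(dx)\sigma(dy)=\int_{\T^d}\sigma(u+g_n)^2\,du\ge v_n^2 .
\]
By Jensen's inequality, every set has capacity zero. We have to show that $\pi_k(\T^d)=0$.

Translate $g_n$ so that its centroid is $0$. Its diameter is at most $\sqrt d$, so its width in every direction is at least a constant multiple of $v_n$. Since $g_n-g_n\subset(d+1)g_n$, there is $b=b(d)>0$ with $\frac12g_n+B(0,bv_n)\subset g_n$. Put $\Sigma(\eps)=\sum_{n\ge k:\,v_n\ge\eps}v_n$. The torus is covered as soon as every point of a $b\eps/2$-net lies in some $\omega_n+\frac12g_n$ with $n\ge k$ and $v_n\ge\eps$. Hence
\[
\pi_k(\T^d)\le C\eps^{-d}\exp(-2^{-d}\Sigma(\eps))\qquad\text{for all }\eps\in(0,1).
\]
If $\pi_k(\T^d)>0$, it follows that $\Sigma(\eps)=O(1+\log(1/\eps))$. Then $\sum_{n\ge k}v_n^2=\int_0^1\Sigma(\eps)\,d\eps$ is finite, a contradiction.

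\emph{Case 2: $\sum v_n^2<\infty$.} Take $k$ so large that $v_n\le1/4$ for all $n\ge k$. We compare one uniform translate of $g_n$ with a Poisson process of translates of intensity one. Let $G\subset\T^d$ be compact and non-empty, and put $r=|\{u:G\subset u+g_n\}|\le v_n$. One translate fails to cover $G$ with probability $1-r$. Let $\beta$ be the probability that the Poisson translates fail to cover $G$. Then $\beta\le e^{-r}\le1-r+v_n^2$.

For a lower bound on $\beta$, fix $x\in G$. Whenever $G\not\subset u+g_n$, choose measurably a point $y(u)\in G\setminus(u+g_n)$. If the Poisson translates cover $G$ but no single one does, then the process has two distinct points $u,u'$ with $x\in u+g_n$ and $y(u)\in u'+g_n$. The expected number of such pairs is at most $v_n^2$. So $\beta\ge1-r-v_n^2$, and altogether
\[
1-2v_n^2\le\frac{\beta}{1-r}\le1+2v_n^2 .
\]
Make this replacement for $n=k,\dots,N$ in turn. At each step, condition on the other sets with indices in this range, and let $G$ be the part of $A$ that they leave uncovered. The products $\prod_{n\ge k}(1\pm2v_n^2)$ are finite and positive. Letting $N\to\infty$ and using compactness, we see that $\pi_k(A)>0$ if and only if $A$ fails to be covered with positive probability in the Poisson model on the torus.

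Cut $A$ into finitely many compact pieces, each contained in a cube of side less than $1-s$. The set $A$ has positive capacity if and only if one of the pieces does, and the same holds for the probability of not being covered. So we may assume that $A$ is a single piece, and lift it to $\R^d$. At most one lift of a translate of $g_n$ meets it. On $A$, the Poisson model on the torus therefore coincides with that of Theorem \ref{t.poisson} for $m=\sum_{n\ge k}\delta_{g_n}$. On $A-A$, the kernel of that model differs from $K$ by a factor that is bounded above and below. Theorem \ref{t.poisson} completes the proof.
\end{proof}

\begin{thebibliography}{MPVZ22}

\bibitem[AM26]{AM} R.~Anttila and M.~Myllyoja. Dvoretzky covering problem for general measures. arXiv:2601.11470, 2026.

\bibitem[AMPS23]{AMPS} N.~Arcozzi, P.~Mozolyako, K.-M.~Perfekt and G.~Sarfatti. Bi-parameter potential theory and Carleson measures for the Dirichlet space on the bidisc. \emph{Discrete Anal.}, 2023.

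\bibitem[BE12]{BE} H.~Bierm\'e and A.~Estrade. Covering the whole space with Poisson random balls. \emph{ALEA Lat. Am. J. Probab. Math. Stat.}, 9:213--229, 2012.

\bibitem[Bil65]{Bi} P.~Billard. S\'eries de Fourier al\'eatoirement born\'ees, continues, uniform\'ement convergentes. \emph{Ann. Sci. \'Ecole Norm. Sup.}, 82:131--179, 1965.

\bibitem[BJT17]{BJT} E.~I.~Broman, J.~Jonasson and J.~Tykesson. The existence phase transition for two Poisson random fractal models. \emph{Electron. Commun. Probab.}, 22, 2017.

\bibitem[BG65]{BG} P.~Businger and G.~H.~Golub. Linear least squares solutions by Householder transformations. \emph{Numer. Math.}, 7:269--276, 1965.

\bibitem[Dvo56]{Dv} A.~Dvoretzky. On covering a circle by randomly placed arcs. \emph{Proc. Nat. Acad. Sci. U.S.A.}, 42:199--203, 1956.

\bibitem[EH78]{EH} Y.~El~H\'elou. Recouvrement du tore $T^q$ par des ouverts al\'eatoires et dimension de Hausdorff de l'ensemble non recouvert. \emph{C. R. Acad. Sci. Paris S\'er. A}, 287, 1978.

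\bibitem[GHSS18]{GHSS} C.~Garban, N.~Holden, A.~Sep\'ulveda and X.~Sun. Negative moments for Gaussian multiplicative chaos on fractal sets. arXiv:1805.00864, 2018.

\bibitem[Har60]{Ha} T.~E.~Harris. A lower bound for the critical probability in a certain percolation process. \emph{Proc. Cambridge Philos. Soc.}, 56:13--20, 1960.

\bibitem[Kah85]{K85} J.-P.~Kahane. \emph{Some random series of functions}. Second edition, Cambridge University Press, 1985.

\bibitem[Kah90]{K90} J.-P.~Kahane. Recouvrements al\'eatoires et th\'eorie du potentiel. \emph{Colloq. Math.}, 60/61:387--411, 1990.

\bibitem[Kah00]{K00} J.-P.~Kahane. Random coverings and multiplicative processes. In \emph{Fractal geometry and stochastics II}, pages 125--146. Birkh\"auser, 2000.

\bibitem[KP76]{KP} J.-P.~Kahane and J.~Peyri\`ere. Sur certaines martingales de Benoit Mandelbrot. \emph{Adv. Math.}, 22:131--145, 1976.

\bibitem[Lyo92]{Ly} R.~Lyons. Random walks, capacity and percolation on trees. \emph{Ann. Probab.}, 20:2043--2088, 1992.

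\bibitem[Man72]{Ma} B.~B.~Mandelbrot. Renewal sets and random cutouts. \emph{Z. Wahrscheinlichkeitstheorie verw. Gebiete}, 22:145--157, 1972.

\bibitem[MPVZ22]{MPVZ} P.~Mozolyako, G.~Psaromiligkos, A.~Volberg and P.~Zorin-Kranich. Carleson embedding on the tri-tree and on the tri-disc. \emph{Rev. Mat. Iberoam.}, 38, 2022.

\bibitem[PP94]{PP} R.~Pemantle and Y.~Peres. Domination between trees and application to an explosion problem. \emph{Ann. Probab.}, 22:180--194, 1994.

\bibitem[She72]{Sh} L.~A.~Shepp. Covering the circle with random arcs. \emph{Israel J. Math.}, 11:328--345, 1972.

\bibitem[Zho26]{Zh} Y.~Zhou. The higher-dimensional Shepp problem: an exact criterion for random ball coverings of tori. arXiv:2609.02156, 2026.

\end{thebibliography}

\end{document}
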